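\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\cH{\mathcal{H}}
\newcommand\cN{\mathcal{N}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cV{\mathcal{V}}
\newcommand\one{\mathbf{1}}
\newcommand\wto{\rightharpoonup}
\newcommand{\cqd}{\hfill$\Box$}
\numberwithin{equation}{section}

\title[Soliton resolution for Beam equations]{Soliton resolution for the radial energy-critical Beam equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the asymptotic behaviour of large solutions of the focusing energy-critical Beam equation
$$u_{tt}+\Delta^2u=|u|^{\frac{8}{n-4}}u,\qquad x\in\R^n,$$
and prove soliton resolution for radial solutions in every dimension $n\ge5$. Each radial solution that stays bounded in the energy space is the sum of a free wave, finitely many rescaled ground states, and a remainder that tends to zero in the energy norm. The decomposition holds continuously in time, both for global solutions and at a finite blow-up time. The main step is a Liouville theorem: a radial weak solution with bounded energy norm that radiates in neither time direction is stationary.
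\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The subject of this paper is the focusing energy-critical Beam equation in dimension $n\ge5$:
\begin{equation}\label{beam}
\begin{cases}
u_{tt}+\Delta^2u=F(u):=|u|^{p-1}u,\qquad x\in\R^n,\\
(u,u_t)|_{t=0}\in\cH:=\dot H^2(\R^n)\times L^2(\R^n).
\end{cases}
\end{equation}
Here $u$ is real-valued, and we fix the exponents
$$p=\frac{n+4}{n-4},\qquad q=p+1=\frac{2n}{n-4},\qquad \kappa=\frac{n-4}{2}.$$
Note that $p\kappa=\kappa+4$ and $n=2\kappa+4$. By a \emph{solution} on an interval $I$ we mean a distributional solution with $\vec u=(u,u_t)\in C(I;\cH)$ that conserves the energy
$$E(\vec u)=\int_{\R^n}\Big(\frac12|u_t|^2+\frac12|\Delta u|^2-\frac1q|u|^q\Big)dx.$$
The equation and the energy are invariant under $u\mapsto\lambda^{\kappa}u(\lambda^2t,\lambda x)$. We write $g_\lambda(x)=\lambda^{-\kappa}g(x/\lambda)$ and $\Lambda=x\cdot\nabla+\kappa$. The radial stationary solutions are $0$ and $\pm W_\lambda$ (see Lemma \ref{lem-stat}), where
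$$W(x)=\big(n(n-4)(n^2-4)\big)^{\frac{n-4}{8}}(1+|x|^2)^{-\kappa}.$$

In terms of $\psi=-\Delta u+iu_t$, the equation \eqref{beam} reads
\begin{equation}\label{schr}
i\psi_t+\Delta\psi=-F(u),\qquad \|\psi\|_{L^2}=\|\vec u\|_{\cH}.
\end{equation}
In the free case $\psi(t)=e^{it\Delta}\psi(0)$. Waves therefore travel with arbitrarily large speed, and every free wave of finite energy tends to zero in $L^q$.

For the linear equation $u_{tt}+(\Delta^2+V)u=0$, the spectral theorem splits a solution into a bound part and a continuous part. Chen, Li, Soffer and Yao \cite{CLSY} proved decay estimates for the continuous part in dimension three. They assume that $\Delta^2+V$ has no positive eigenvalue, and they determine the effect of each kind of zero resonance on their bounds.

In \eqref{beam} the potential $V=-|u|^{p-1}$ is created by the solution. It is large and depends on time, and for radial $u$ the energy norm gives only the borderline bound $|V|\lesssim|x|^{-4}$. The \emph{soliton resolution conjecture} predicts that the splitting survives, with a bound part made of decoupled stationary solutions. Our aim is to prove this for radial solutions, with no spectral hypothesis and no restriction on the size of the data.

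\subsection{Main results}
We write $X\lesssim Y$ for $X\le CY$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The norm of $L^a(\R^n)$ is $\|\cdot\|_a$, and radial functions are regarded as functions of $r=|x|$.

\begin{theorem}\label{thm-main}
Let $n\ge5$ and $0<T_+\le\infty$. Let $u$ be a radial solution of \eqref{beam} on $[0,T_+)$ such that
\begin{equation}\label{bounded}
\sup_{0\le t<T_+}\|\vec u(t)\|_{\cH}<\infty.
\end{equation}
Then there exist a finite energy solution $u_L$ of $\partial_t^2u_L+\Delta^2u_L=0$, an integer $N\ge0$, signs $\iota_1,\dots,\iota_N\in\{\pm1\}$ and positive continuous functions $\lambda_1,\dots,\lambda_N$ such that, as $t\to T_+$,
\begin{equation}\label{resolution}
\Big\|\vec u(t)-\vec u_L(t)-\sum_{j=1}^N\iota_j\big(W_{\lambda_j(t)},0\big)\Big\|_{\cH}\to0,
\end{equation}
and
\begin{equation}\label{scales}
\frac{\lambda_j(t)}{\lambda_{j+1}(t)}\to0\ \ (j<N),\qquad
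\frac{\lambda_j(t)^2}{\min\{t,\,T_+-t\}}\to0\ \ (j\le N).
\end{equation}
\end{theorem}

\begin{remark}\rm
We add three comments on Theorem \ref{thm-main}.
\begin{itemize}
\item[(i)] If $T_+=\infty$, then
$$E(\vec u)=NE(W,0)+\tfrac12\|\vec u_L(0)\|_{\cH}^2,\qquad \|u(t)\|_q^q\to N\|W\|_q^q.$$
Thus the failure of decay is quantized. In particular, a bounded global radial solution with $E(\vec u)<E(W,0)$ scatters.
\item[(ii)] If $T_+<\infty$, one may replace $\vec u_L(t)$ by the fixed element $\vec u_L(T_+)$ of $\cH$. So either $\vec u(t)$ converges in $\cH$, or ground states collapse at scales $o(\sqrt{T_+-t})$.
\item[(iii)] Radial symmetry and \eqref{bounded} are also the hypotheses of the theorem of Jendrej and Lawrie \cite{JL} for the wave equation. We do not treat non-radial or unbounded solutions, and we do not decide which $N$ and which signs occur.
\end{itemize}
\end{remark}

Theorem \ref{thm-main} is a consequence of a rigidity statement. Let $\cN$ be the set of real radial distributional solutions of $u_{tt}+\Delta^2u=F(u)$ on $\R\times\R^n$ for which $\vec u$ is bounded and weakly continuous in $\cH$, and
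\begin{equation}\label{nonrad}
e^{-it\Delta}\psi(t)\wto0\quad\text{in }L^2\quad\text{as }t\to\pm\infty.
\end{equation}
We call the elements of $\cN$ \emph{non-radiative solutions}.

\begin{theorem}\label{thm-rigid}
Let $n\ge5$. Then $\cN=\{0\}\cup\{\pm W_\lambda:\lambda>0\}$.
\end{theorem}

\begin{remark}\label{rem-rigid}\rm
Two features of Theorem \ref{thm-rigid} deserve mention.
\begin{itemize}
\item[(i)] It assumes neither compactness of the trajectory, nor conservation of energy, nor any Strichartz bound. It therefore applies to weak limits of solutions.
\item[(ii)] It is a nonlinear counterpart of the absence of positive eigenvalues, and the linear statement is false (see \cite[Section 7.1]{FSWY}). Indeed, let $\varphi\ge0$ be a nonzero radial test function, $\phi=(1-\Delta)^{-1}\varphi$ and $V=\phi^{-1}(1+\Delta)\varphi\in C_0^\infty$. Then $\phi(x)\cos t$ solves $u_{tt}+(\Delta^2+V)u=0$ and satisfies \eqref{nonrad}.
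\end{itemize}
\end{remark}

\subsection{Further remarks and backgrounds}

\subsubsection{Beam equations}
Besides \cite{CLSY}, we refer to \cite{CCWY} and its bibliography for linear decay estimates with a potential. Levandosky and Strauss \cite{LS} found a Morawetz estimate for the defocusing Beam equation with a mass term. Pausader \cite{P07,P10} proved scattering for that equation when $n\ge2$ and the power lies strictly between the $L^2$-critical and the energy-critical ones. We know of no earlier soliton resolution theorem for \eqref{beam}, even along a sequence of times.

\subsubsection{Classical wave equations}
The closest results concern the radial energy-critical wave equation. Duyckaerts, Kenig and Merle proved the resolution in dimension three \cite{DKM13} and in all odd dimensions \cite{DKM23}. Dimensions four and six were treated in \cite{DKMM,CDKM}, and all dimensions $n\ge4$ by Jendrej and Lawrie \cite{JL}. From these works we take the emphasis on non-radiative solutions, the idea of relating the largest scale to the far field, and the virial functional whose derivative is the kinetic energy. Their proofs rely on finite speed of propagation, which \eqref{beam} lacks. Moreover, the evanescent waves in Remark \ref{rem-rigid}(ii) show that the free Beam equation has infinitely many independent non-radiative solutions outside a ball.

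\subsubsection{Schr\"odinger type equations}
For nonlinear Schr\"odinger equations, Tao \cite{Tao} obtained a compact attractor for bounded radial solutions of intercritical equations in high dimensions. Liu and Soffer \cite{LiuS} and Soffer and Wu \cite{SW} decomposed solutions of very general equations into a free wave and a weakly localized part, which may still spread. These results do not identify the bound part. A full resolution is known for some models with a self-dual or integrable structure, see for instance \cite{KKO,KK}. We use no structure of that kind.

\subsection{The outline of the proof}
Rescalings of a bounded solution around times $t_k\to T_+$ converge weakly to elements of $\cN$. Given Theorem \ref{thm-rigid}, this yields the decomposition in $L^q$. Conservation of energy and a time-averaged form of the double Duhamel argument (cf. \cite{Tao}) then give convergence in $\cH$.

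To prove Theorem \ref{thm-rigid}, let $R(t)$ be the radius beyond which $r^\kappa|u(t,r)|$ is small. The argument has four steps.
\begin{itemize}
\item[(1)] We show that $R(t)^2=o(|t|)$. A limit at the parabolic scale vanishes at $t=0$ and does not radiate at $t=\infty$. After a pseudo-conformal transformation it vanishes at two finite times, and a unique continuation argument in the spirit of Kenig, Ponce and Vega \cite{KPV} shows that it is zero.
\item[(2)] If $R$ is bounded, then $u$ decays fast enough for the virial identity to hold without a cut-off, and $u$ is stationary.
\item[(3)] If $R$ is unbounded, then $u$ looks like a ground state whose scale $\mu$ varies slowly. The absence of radiation forces $\pm\mu^\kappa$ to be a polynomial in time, and the virial identity forces $\mu^2$ to be convex when $n\ge9$. Only $\mu^2=c|t|$ is compatible with these constraints, and only if $4$ divides $n$.
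\item[(4)] In these resonant dimensions we expand the non-radiation condition to the next order. The new term has a sign. It makes $c$ grow from one dyadic time scale to the next, contrary to (1).
\end{itemize}

Section 2 collects the estimates for the free operator. Theorem \ref{thm-rigid} is proved in Section 3 and Theorem \ref{thm-main} in Section 4. The Appendix contains the virial identity and the classification of stationary solutions.

\section{The estimates for the free case}
Let $P_M$, $M\in2^{\mathbb Z}$, be Littlewood-Paley projections with real radial symbols supported in $M/2\le|\xi|\le2M$. The letter $A$ denotes an exponent that may be taken as large as we wish. The radial Sobolev inequality and Rellich's inequality give, for radial $g\in\dot H^2$,
\begin{equation}\label{radial}
\|r^\kappa g\|_\infty\lesssim\|\Delta g\|_2,\qquad
\|g\|_q^q\lesssim\|r^\kappa g\|_\infty^{q-2}\|\Delta g\|_2^2 .
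\end{equation}
We also use that, for $\phi_1,\phi_2\in L^2$,
\begin{equation}\label{weak0}
\big\langle e^{it\Delta}\phi_1,\lambda^{-n/2}\phi_2(\cdot/\lambda)\big\rangle\to0\quad\text{as }|t|+|\log\lambda|\to\infty .
\end{equation}
By density it is enough to check this when $\hat\phi_1,\hat\phi_2\in C_0^\infty(\R^n\setminus\{0\})$. Then either the Fourier supports separate or the dispersive estimate applies.

\subsection{Non-radiative waves with a given source}
For $0\le b\le1$ set
$$Z_b(t,r)=\min\Big\{1,\ \frac{(1+b|t|+br^2)^{1/2}}{r}\Big\}.$$
Throughout this subsection $u$ and $G$ are real and radial, $\vec u$ is bounded and weakly continuous in $\cH$, the condition \eqref{nonrad} holds, and
\begin{equation}\label{source}
u_{tt}+\Delta^2u=G\ \text{ on }\R\times\R^n,\qquad |G(t,r)|\le r^{-\kappa-4}Z_b(t,r)^\alpha .
\end{equation}
All constants are independent of $b$, $u$ and $G$. The first lemma uses the decomposition into incoming and outgoing waves of \cite{KTV,KVZ}.

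\begin{lemma}\label{lem-point}
If $\alpha>0$ and $\alpha\ne\kappa$, then
$$r^\kappa\big(|u|+r|u_r|+r^2|\psi|\big)\lesssim Z_b^{\min\{\alpha,\kappa\}}.$$
\end{lemma}

\begin{proof}
Let $\cJ(z)$ be the mean of $e^{iz\omega_1}$ over $\omega\in S^{n-1}$. This is the kernel of the radial Fourier transform. We have $\cJ(z)=1-\frac{z^2}{2n}+O(z^4)$. For $z\ge0$ we also have $\cJ=\cJ_++\overline{\cJ_+}$, where $e^{-iz}\cJ_+(z)$ is a symbol of order $-\frac{n-1}2=-\kappa-\frac32$. By \eqref{nonrad} and Duhamel's formula,
\begin{equation}\label{duhamel}
\hat\psi(t,\xi)=-i\int_0^\infty e^{i\tau\xi^2}\hat G(t+\tau,\xi)\,d\tau
=i\int_0^\infty e^{-i\tau\xi^2}\hat G(t-\tau,\xi)\,d\tau
\end{equation}
in the sense of distributions in $\xi>0$.

Let $\beta$ be real, smooth and supported in $[\frac12,2]$. In the inversion formula for $\beta(|D|/M)\psi$ we use the first expression in \eqref{duhamel} with $\cJ_+(r\xi)$, and the second with $\overline{\cJ_+}(r\xi)$. After rescaling we obtain
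\begin{equation}\label{rep}
\beta(|D|/M)\psi(t,r)=M^{\kappa+2}\int_0^\infty\!\!\int_0^\infty\big(KG_M^++\overline KG_M^-\big)\rho^{\kappa-1}d\rho\,d\tau .
\end{equation}
Here $G_M^\pm=(\rho/M)^{\kappa+4}G(t\pm\tau M^{-2},\rho/M)$ and $K=K(\tau,Mr,\rho)$, with
$$K(\tau,y,\rho)=-ic_n\int e^{i\tau\xi^2}\cJ_+(y\xi)\cJ(\rho\xi)\beta(\xi)\xi^{n-1}d\xi,\qquad c_n>0 .$$
The phases in $K$ are $\tau\xi^2+(y\pm\rho)\xi$. Put $L=1+\tau+y+\rho$. Unless $\rho\sim\tau+y$, their derivatives have size $\tau+y+\rho$. Integration by parts and van der Corput's lemma give, for some $c>0$,
\begin{equation}\label{kernel}
|K|\lesssim L^{-A}+K^{\rm st},\qquad
K^{\rm st}=\one_{\{\rho\ge cL\}}\langle\tau\rangle^{-\frac12}\big(\langle y\rangle\rho\big)^{-\kappa-\frac32}.
\end{equation}
Integrating first over $\tau\lesssim\rho$ and then over $\rho\gtrsim\langle y\rangle$, we find
\begin{equation}\label{kernel-st}
\iint K^{\rm st}\rho^{\kappa-1}d\rho\,d\tau\lesssim\langle y\rangle^{-\kappa-\frac52}.
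\end{equation}

Now take $y=Mr$ and write $Z=Z_b(t,r)$. The definition of $Z_b$ gives
$$Z_b(t\pm\tau M^{-2},\rho/M)\lesssim\min\{1,LZ/\rho\}.$$
Hence $|G_M^\pm|\lesssim Z^\alpha$ on the support of $K^{\rm st}$, while
$$\iint L^{-A}|G_M^\pm|\rho^{\kappa-1}d\rho\,d\tau
\lesssim\langle y\rangle^{-n}\int_0^\infty\frac{\min\{1,Z/\rho\}^\alpha}{\langle\rho\rangle^{n}}\rho^{\kappa-1}d\rho
\lesssim\langle y\rangle^{-n}Z^{\min\{\alpha,\kappa\}}.$$
The formula \eqref{rep} applies to $P_M\psi$, and with another $\beta$ its real part gives $M^2P_Mu$. Therefore
$$r^\kappa|P_Mu|+r^{\kappa+2}|P_M\psi|\lesssim(Mr)^\kappa\langle Mr\rangle^{-\kappa-\frac12}Z^{\min\{\alpha,\kappa\}},$$
and the right side is summable in $M$. The bound for $u_r$ follows from the bounds for $u$ and $\Delta u=r^{1-n}(r^{n-1}u_r)_r$ on $[r,2r]$.
\end{proof}

Next we express the absence of radiation through the moments
\begin{equation}\label{moments}
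\ell(t)=\int_{b|x|^2\le1}G(t,x)\,dx,\qquad m(t)=\int_{b|x|^2\le1}|x|^2G(t,x)\,dx .
\end{equation}
When $\alpha=\kappa+4$, the bound in \eqref{source} gives
\begin{equation}\label{moment-bound}
\int_{b|x|^2\le1}|x|^i|G(t,x)|\,dx\lesssim(1+b|t|)^{\frac{\kappa+i}2},\qquad 0\le i\le3 .
\end{equation}

\begin{lemma}\label{lem-moment}
Let $\alpha=\kappa+4$ and $\hat\varphi\in C_0^\infty(\R\setminus\{0\})$. If $0<\omega\le1$, $b\le\omega$ and $b|t_0|\le S$, then
$$\int_\R\varphi(\sigma)\,\ell\Big(t_0+\frac\sigma\omega\Big)d\sigma
=\frac{\omega}{2n}\int_\R(|D|\varphi)(\sigma)\,m\Big(t_0+\frac\sigma\omega\Big)d\sigma+O_{\varphi,S}(\omega^{3/2}).$$
In particular, the left side is $O_{\varphi,S}(\omega)$.
\end{lemma}

\begin{proof}
Let $\Phi(\sigma,\rho)=\frac1{2\pi}\int e^{i\sigma\tau}\hat\varphi(\tau)\cJ(|\tau|^{1/2}\rho)\,d\tau$. The two expressions in \eqref{duhamel} agree and $G$ is real, so $\int_\R e^{\pm it\xi^2}\hat G(t,\xi)\,dt=0$ for $\xi>0$. It follows that
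\begin{equation}\label{orth}
\iint G(t_0+\sigma/\omega,x)\,\Phi(\sigma,\omega^{1/2}|x|)\,dx\,d\sigma=0 .
\end{equation}
We use Taylor's formula for $\rho\le1$, and the argument that gave \eqref{kernel} for $\rho\ge1$. This shows that
$$\Big|\Phi-\one_{\{b\rho^2\le\omega\}}\Big(\varphi-\frac{\rho^2}{2n}|D|\varphi\Big)\Big|
\lesssim\one_{\{b\rho^2\le\omega\}}\frac{\rho^3}{\langle\sigma\rangle^{A}}+\one_{\{\rho\ge1\}}\frac{\rho^{-n/2}}{\langle\sigma/\rho\rangle^{A}}.$$
By \eqref{moment-bound}, the first term on the right contributes $O(\omega^{3/2})$ to \eqref{orth}. For $\rho\ge1$ we have $Z_b(t_0+\sigma/\omega,\rho\,\omega^{-1/2})^2\lesssim_S\omega\langle\sigma/\rho\rangle$. So the second term contributes at most a constant times
$$\omega^{-\frac\kappa2}\,\omega^{\frac{\kappa+4}2}\int_1^\infty\rho^{\kappa-\frac n2}d\rho=\omega^2 .\qedhere$$
\end{proof}

\begin{lemma}\label{lem-ut}
If $\alpha=\kappa+4$ and $b=0$, then $r^{\kappa+2}|u_t|\lesssim r^{-\kappa-\frac32}$.
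\end{lemma}

\begin{proof}
The imaginary part of \eqref{rep} reads, with $y=Mr$,
$$r^{\kappa+2}P_Mu_t=y^{\kappa+2}\iint\operatorname{Im}K(\tau,y,\rho)\,(G_M^+-G_M^-)\,\rho^{\kappa-1}d\rho\,d\tau .$$
It suffices to bound this by $r^{-\kappa-\frac32}y^{\kappa+2}\langle y\rangle^{-\kappa-\frac52}$. As in \eqref{kernel},
$$|K(\tau,y,\rho)-K(\tau,y,0)|\lesssim\min\{1,\rho^2\}(1+\tau+y)^{-A}+K^{\rm st}.$$
Moreover $|G_M^\pm|\le(M/\rho)^{\kappa+\frac32}$, which is $O(r^{-\kappa-\frac32})$ on the support of $K^{\rm st}$. By \eqref{kernel-st}, this difference makes an acceptable contribution.

The term with $K(\tau,y,0)$ is a constant multiple of
$$y^{\kappa+2}M^\kappa\int_\R g(\tau)\,\ell(t+\tau M^{-2})\,d\tau,\qquad g(\tau)=\operatorname{sgn}\tau\,\operatorname{Im}K(|\tau|,y,0).$$
The function $g$ has mean zero, and both $\|\langle\tau\rangle g\|_{L^1}$ and the total variation of $g$ are $O(\langle y\rangle^{-A})$. Its Littlewood-Paley piece of frequency $\nu$ therefore has $L^1$ norm $O(\langle y\rangle^{-A}\min\{\nu,\nu^{-1}\})$. By Lemma \ref{lem-moment} and \eqref{moment-bound}, the corresponding piece of $\ell(t+\tau M^{-2})$ is bounded by $C\min\{1,\nu M^2\}\le C(\nu M^2)^{3/4}$. Summing over dyadic $\nu$, we see that the integral is $O(\langle y\rangle^{-A}M^{3/2})$. This is again acceptable.
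\end{proof}

\subsection{A Carleman estimate}
The next lemma is a variant of the estimate of Kenig, Ponce and Vega \cite{KPV}, and its proof uses their splitting according to the sign of $\xi_1$. We need a version in which the equation holds only in a half-space. For $a>0$, $\mu\ge1$ and $1\le B\le\infty$ let
\begin{equation}\label{weight}
w(y_1)=\one_{\{y_1>a\}}\min\{e^{\mu(y_1-a)},B\}.
\end{equation}

\begin{lemma}\label{lem-carleman}
Let $f\in L^\infty(\R;L^2(\R^n))$ vanish for $\tau\notin[0,1]$. Suppose that $(i\partial_\tau+\Delta)f=G$ on $\R\times\{y_1>0\}$, and that $\one_{\{y_1>a\}}G\in L^1L^2$ for every $a>0$. Then
$$\|wf\|_{L^\infty L^2}\le C_\mu\big(\|wG\|_{L^1L^2}+C_{a,f}\big),$$
where $C_\mu$ depends only on $\mu$, and $C_{a,f}$ is independent of $\mu$ and $B$. When $B=\infty$ one can take $C_\mu=1$.
\end{lemma}

\begin{proof}
Let $\chi(y_1)$ be smooth, equal to $0$ for $y_1\le a/4$ and to $1$ for $y_1\ge a/2$. Then
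$$(i\partial_\tau+\Delta)(\chi f)=H:=\one_{\{y_1>a\}}G+G_1+\partial_1G_2,$$
where $G_1,G_2\in L^1L^2$ are supported in $\{y_1\le a\}$ and $\{y_1\le a/2\}$ respectively, and do not depend on $\mu$ or $B$.

The entire function $\gamma(\zeta)=\pi^{-1/2}\int_\zeta^{+\infty}e^{-z^2}dz$ satisfies $\gamma(\zeta)+\gamma(-\zeta)=1$. Duhamel's formula from the two ends of $[0,1]$ gives
$$\chi f(\tau)=\int_0^1S(\tau-\tau')H(\tau')\,d\tau',\qquad S(s)=\mp ie^{is\Delta}\gamma(\pm D_1)\ \text{ for }\pm s>0,$$
where $D_1=-i\partial_1$. Put $e_\mu=e^{\mu(y_1-a)}$. Shifting the contour in $\xi_1$, we get
\begin{equation}\label{conj}
e_\mu S(s)e_\mu^{-1}=\mp ie^{is\mu^2}e^{is\Delta}\beta_s(D_1),\qquad
\beta_s(\xi)=e^{2s\mu\xi}\gamma\big(\pm(\xi+i\mu)\big).
\end{equation}
Since $\gamma$ has Gaussian decay at $+\infty$, we have $|\beta_s|\le C_\mu$ for $|s|\le1$. Thus $S(s)$ is bounded on $L^2$ both with and without the weight $e_\mu$. Splitting a function $h$ according to whether $e_\mu\le B$, we obtain
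$$\|wS(s)h\|_2\le C_\mu\|\min\{e_\mu,B\}h\|_2 .$$
This controls the first two terms of $H$.

For the third term, write $e_\mu\partial_1G_2=(\partial_1-\mu)(e_\mu G_2)$, and note that $\mu e_\mu\le2/a$ on the support of $G_2$. It remains to show that
$$\big\|\one_{\{y_1>a\}}e^{is\Delta}\beta_s(D_1)D_1\one_{\{y_1\le a/2\}}\big\|_{L^2\to L^2}\le C_\mu(1+a^{-1}).$$
The evolution in $(y_2,\dots,y_n)$ is unitary, so this is a one-dimensional question. Let $s>0$. On $\xi>0$ the symbol $\xi\beta_s(\xi)$ is bounded. The other half of the symbol has the kernel
$$\frac1{2\pi}\int_{-\infty}^0e^{iz\xi-is\xi^2}\beta_s(\xi)\,\xi\,d\xi,\qquad z\ge a/2 .$$
We rotate the half-line to $\arg\xi=7\pi/8$. In the sector swept out, $e^{-is\xi^2}\beta_s(\xi)$ is bounded by $C_\mu$. So the kernel is at most $C_\mu z^{-2}$, which suffices. For $s<0$ we exchange the two half-lines and rotate to $\arg\xi=\pi/8$.

Finally let $B=\infty$ and $wG\in L^1L^2$. By what we have proved, $e_\mu\chi f\in L^\infty L^2$. This function solves $(i\partial_\tau+\Delta-2\mu\partial_1+\mu^2)(e_\mu\chi f)=e_\mu H$. Take the Fourier transform in $y$, and integrate from $\tau=0$ when $\xi_1<0$ and from $\tau=1$ when $\xi_1>0$. This gives the same representation, with $\beta_s$ in \eqref{conj} replaced by $e^{2s\mu\xi}\one_{\{s\xi<0\}}$. The new symbol is bounded by $1$, also in the sectors used above. Repeating the estimates proves the last assertion.
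\end{proof}

\subsection{Small sources}
For $0\le\delta\le\frac14$ define $a_\delta\in(1,2)$ by $n/a_\delta=\kappa+4+\delta$, and set
$$\|G\|_{Y_\delta}=\Big(\sum_MM^{2\delta}\|P_MG\|_{a_\delta}^2\Big)^{1/2}.$$
These norms are invariant under $G\mapsto\lambda^{-\kappa-4}G(\cdot/\lambda)$, and $a_0=q'$. We have
\begin{equation}\label{besov}
\|G\|_{Y_{1/8}}^2\lesssim\|G\|_{q'}\|G\|_{Y_{1/4}},\qquad \|F(g)\|_{Y_{1/4}}\lesssim\|\Delta g\|_2^p .
\end{equation}
The first bound follows from H\"older's inequality and $L^{q'}\subset Y_0$. For the second, let $n/c=\kappa+\frac14$. Then
$$\|F(g(\cdot+y))-F(g)\|_{a_{1/4}}\lesssim\|g\|_q^{p-1}\|g(\cdot+y)-g\|_c,$$
and we use the description of Besov norms by differences and the embedding $\dot H^2\subset\dot B^{1/4}_{c,2}$.

\begin{lemma}\label{lem-small}
Let $h$ be bounded and weakly continuous from $[t_0,T_+)$ to $L^2$, and let $(i\partial_t+\Delta)h=G$ with $\|G(t)\|_{Y_{1/8}}\le\eta$. If $e^{-it\Delta}h(t)\wto0$ as $t\to T_+$, then
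$$\liminf_{t\to T_+}\|h(t)\|_2\lesssim\eta.$$
\end{lemma}

\begin{proof}
If $T_+=\infty$, let $J=[T,2T]$ with $T\to\infty$. Otherwise let $J=[T_+-2T,T_+-T]$ with $T\to0$. Choose a dyadic $M_0\sim T^{-1/2}$. We have
\begin{equation}\label{two-duhamel}
h(t)=i\int_t^{T_+}e^{i(t-s)\Delta}G(s)\,ds=e^{i(t-t_0)\Delta}h(t_0)-i\int_{t_0}^te^{i(t-s)\Delta}G(s)\,ds,
\end{equation}
where the first integral converges weakly. Bernstein's inequality gives $\|P_{\le M_0}G\|_2\lesssim M_0^2\eta$. Using the first formula if $T_+<\infty$ and the second if $T_+=\infty$, we obtain $\|P_{\le M_0}h(t)\|_2\lesssim\eta+o(1)$ on $J$.

For $M>M_0$ we compute $\|P_Mh(t)\|_2^2$ by pairing the two formulas in \eqref{two-duhamel}. The terms containing $h(t_0)$ add up to
$$\Big\langle e^{-it\Delta}h(t),\sum_{M>M_0}P_M^2e^{-it_0\Delta}h(t_0)\Big\rangle .$$
This is $o(1)$ on $J$, since the second factor converges in $L^2$. Put $g_M=M^{1/8}\|P_MG\|_{a_{1/8}}$. By the dispersive and Bernstein inequalities, the remaining term for a given $M$ is at most a constant times
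$$\int_t^{T_+}\!\!\int_{t_0}^t\frac{M^4g_M(s)g_M(s')}{\langle M^2(s-s')\rangle^{17/8}}\,ds'\,ds
\lesssim\int_{t_0}^{T_+}\frac{M^2g_M(s)^2}{\langle M^2(s-t)\rangle^{9/8}}\,ds .$$
Since $M^2T\gtrsim1$, the mean over $t\in J$ of $M^2\langle M^2(s-t)\rangle^{-9/8}$ is at most $CT^{-1}\langle\operatorname{dist}(s,J)/T\rangle^{-9/8}$. This bound does not depend on $M$, and its integral in $s$ is $O(1)$. As $\sum_Mg_M(s)^2\le\eta^2$, the mean of $\|h\|_2^2$ over $J$ is $O(\eta^2)+o(1)$.
\end{proof}

\section{The rigidity of non-radiative solutions}
In this section we prove Theorem \ref{thm-rigid}. The class $\cN$ is invariant under scaling, time translation and time reversal. It contains the stationary solutions by \eqref{weak0}. Let $\epsilon_0=\epsilon_0(n)>0$ be the small constant fixed in Lemma \ref{lem-ext} below. For $u\in\cN$ define
$$R(t)=\sup\{r>0:\ r^\kappa|u(t,r)|>\epsilon_0\},\qquad R^*(T)=\sup_{|t|\le T}R(t),$$
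with $\sup\emptyset=0$. In view of Lemma \ref{lem-stat}, Theorem \ref{thm-rigid} reduces to the following two propositions.

\begin{proposition}\label{prop-bounded}
If $u\in\cN$ and $R$ is bounded, then $u$ is stationary.
\end{proposition}

\begin{proposition}\label{prop-unbounded}
For every $u\in\cN$ the function $R$ is bounded.
\end{proposition}

We begin with two lemmas. In the first one the nonlinearity may be switched off outside an interval, as will be needed in Section 4.

\begin{lemma}\label{lem-compact}
Let $u_k$ be real radial solutions of $\partial_t^2u_k+\Delta^2u_k=\one_{J_k}(t)F(u_k)$ in $\mathcal D'(\R\times\R^n)$, where the $J_k$ are intervals. Suppose that the $\vec u_k$ are weakly continuous and uniformly bounded in $\cH$. Then $e^{-it\Delta}\psi_k(t)$ has weak limits $\psi_k^\pm$ as $t\to\pm\infty$.

If $\psi_k^\pm\wto0$, then a subsequence converges to some $U\in\cN$, in the sense that $\vec u_k(t)\wto\vec U(t)$ locally uniformly in $t$, and $(u_k,\partial_ru_k)\to(U,\partial_rU)$ locally uniformly on $\R\times(0,\infty)$. Along this subsequence the endpoints of $J_k$ converge, and $\vec U$ vanishes outside the limit interval.
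\end{lemma}

\begin{proof}
For a Schwartz function $\phi$ we have
\begin{equation}\label{cook}
\big|\partial_t\langle e^{-it\Delta}\psi_k(t),\phi\rangle\big|\le\|F(u_k)\|_{q'}\|e^{it\Delta}\phi\|_q\le C_\phi\langle t\rangle^{-2}.
\end{equation}
Hence $\psi_k^\pm$ exist, and a subsequence of $e^{-it\Delta}\psi_k(t)$ converges weakly, uniformly in $t\in[-\infty,\infty]$. The limit satisfies \eqref{nonrad}. Weak convergence of radial functions in $\dot H^2$ implies convergence in $C^1_{\rm loc}(0,\infty)$. Together with \eqref{radial}, this shows that $U_{tt}+\Delta^2U=\one_JF(U)$, where $J$ is the limit of $J_k$. On a half-line disjoint from $J$ the limit is a free wave, and so it is zero by \eqref{nonrad}. Thus $\one_JF(U)=F(U)$.
\end{proof}

\begin{lemma}\label{lem-ext}
If $\epsilon_0$ is small enough, the following holds. Let $u\in\cN$ and $0\le b\le1$, and suppose that $R(t)^2\le1+b|t|$ for all $t$. Then
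\begin{equation}\label{ext}
r^\kappa\big(|u|+r|u_r|+r^2|\psi|\big)\lesssim Z_b^\kappa,\qquad |F(u)|\lesssim r^{-\kappa-4}Z_b^{\kappa+4}.
\end{equation}
The constants depend only on $n$ and on an upper bound for $\sup_t\|\psi(t)\|_2$.
\end{lemma}

\begin{proof}
It suffices to treat $b>0$, since we may then let $b\to0$. Fix $\alpha\in(\kappa/p,\kappa)$. The quantity $X=\sup r^\kappa|u|Z_b^{-\alpha}$ is finite, because $Z_b\ge\sqrt b$. Where $Z_b<1$ we have $r>R(t)$. Hence, by \eqref{radial},
$$r^{\kappa+4}|F(u)|\le(C+\epsilon_0^{p-1}X)Z_b^\alpha .$$
Lemma \ref{lem-point} gives $X\le C_n(C+\epsilon_0^{p-1}X)$. We choose $\epsilon_0$ with $C_n\epsilon_0^{p-1}\le\frac12$, and get $X\lesssim1$. Thus $|F(u)|\lesssim r^{-\kappa-4}Z_b^{p\alpha}$ with $p\alpha>\kappa$. A second application of Lemma \ref{lem-point} gives \eqref{ext}.
\end{proof}

\subsection{The parabolic scale}

\begin{proposition}\label{prop-uc}
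If $u\in\cN$ and $\vec u(0)=0$, then $u=0$.
\end{proposition}

\begin{proof}
By time reversal it is enough to consider $t>0$. Define $f$ by
$$\psi(t,x)=(1+t)^{-\frac n2}e^{\frac{i|x|^2}{4(1+t)}}f(\tau,y),\qquad \tau=\frac t{1+t},\quad y=\frac x{1+t}.$$
This transformation is unitary on $L^2$ and preserves free solutions, so
$$e^{-i\tau\Delta}f(\tau)=e^{-i|y|^2/4}e^{-it\Delta}\psi(t).$$
Hence $f(\tau)\wto0$ as $\tau\to0$ and as $\tau\to1$. We extend $f$ by zero. On $\{y_1>0\}$ the function $G=(i\partial_\tau+\Delta)f$ is $(1+t)^2$ times the transform of $-F(u)$.

Regard the weight \eqref{weight} as the function $w=w(x_1/(1+t))$, and put $X=\|w\psi\|_{L^\infty((0,\infty);L^2)}=\|wf\|_{L^\infty L^2}$. By \eqref{radial} we have $|F(u)|\lesssim|x|^{-4}|u|$, and so
\begin{equation}\label{uc1}
\|wG\|_{L^1L^2}=\int_0^\infty\|wF(u)\|_2\,dt\lesssim a^{-4}\int_0^\infty\frac{\|wu(t)\|_2}{(1+t)^4}\,dt .
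\end{equation}
Now $u(t)=\int_0^t\operatorname{Im}\psi(t')\,dt'$, and $w$ is nonincreasing in $t$. Therefore $\|wu(t)\|_2\le tX$ and $\|wG\|_{L^1L^2}\lesssim a^{-4}X$. The case $B=1$ shows that Lemma \ref{lem-carleman} applies.

Fix $\mu$, and take $a$ so large that $C_\mu\|wG\|_{L^1L^2}\le X/2$. For $B<\infty$ we know that $X<\infty$, so $X\le2C_\mu C_{a,f}$. Letting $B\to\infty$, we find that $X<\infty$ for $B=\infty$. Since $\psi\in L^\infty L^2$, this finiteness then holds for all $a>0$ and all $\mu\ge1$.

Now take $B=\infty$ and any $a>0$. If $x_1>a(1+t)$ and $0<t'<t$, then
$$\frac{x_1}{1+t'}-\frac{x_1}{1+t}\ge a\,\frac{t-t'}{1+t}.$$
It follows that
$$\|wu(t)\|_2\le X\int_0^te^{-\mu a\frac{t-t'}{1+t}}dt'\le\frac{1+t}{\mu a}X .$$
By \eqref{uc1} and the last assertion of Lemma \ref{lem-carleman}, $X\le C\mu^{-1}a^{-5}X+C_{a,f}$. So $X$ stays bounded as $\mu\to\infty$, which means that $\psi=0$ for $x_1>a(1+t)$. As $a$ is arbitrary and $\psi$ is radial, $\psi=0$.
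\end{proof}

As a consequence, every $u\in\cN$ satisfies
\begin{equation}\label{sub}
R^*(T)<\infty\ \text{ for all }T,\qquad R^*(T)^2/T\to0\ \text{ as }T\to\infty .
\end{equation}
Indeed, let $r_k\to\infty$. The solutions $r_k^\kappa u(r_k^2t,r_kx)$ have initial data tending weakly to zero. By Lemma \ref{lem-compact} and Proposition \ref{prop-uc}, they converge to zero locally uniformly. Hence, for every $C$, we have $r^\kappa|u(t,r)|\to0$ as $r\to\infty$, uniformly in $|t|\le Cr^2$. This proves \eqref{sub}.

\subsection{The case of bounded radius}

\noindent\textbf{The proof of Proposition \ref{prop-bounded}.}
After rescaling, $R\le1$. By Lemma \ref{lem-ext} with $b=0$ and Lemma \ref{lem-ut}, for $r\ge1$,
\begin{equation}\label{tail}
r^n|u_t\Lambda u|\lesssim r^{2-(\kappa+\frac32)-\kappa}\le r^{-\frac12}.
\end{equation}
So $\cV(t)=-\int u_t\Lambda u\,dx$ converges absolutely and is bounded in $t$. Letting $\varrho\to\infty$ in Lemma \ref{lem-virial}, we get
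$$\cV(t_2)-\cV(t_1)=2\int_{t_1}^{t_2}\|u_t\|_2^2\,dt .$$
Thus $u_t\in L^2(\R\times\R^n)$, and there are times $t_k^\pm\to\pm\infty$ with $\|u_t(t_k^\pm)\|_2\to0$. Using the Cauchy-Schwarz inequality on a large ball and \eqref{tail} outside it, we see that $\cV(t_k^\pm)\to0$. Hence $u_t=0$.
\cqd

\subsection{The case of unbounded radius}
To prove Proposition \ref{prop-unbounded}, we fix $u\in\cN$ with $R^*(T)\to\infty$ and look for a contradiction.

It is convenient to label a stationary solution by the integral of its source. We have $\int F(\pm W_\mu)\,dx=\pm\mu^\kappa\int W^pdx$. So for each $l\in\R$ there is exactly one radial stationary solution $Q[l]$ with $\int F(Q[l])\,dx=l$. Since $W^p=O(|x|^{-n-4})$, scaling gives
\begin{equation}\label{second}
\int|x|^2F(Q[l])\,dx=c_1\,l\,|l|^{2/\kappa},\qquad 0<c_1<\infty .
\end{equation}

\subsubsection{\textbf{The slow limit}}
From now on $T$ and $T'$ denote large powers of $2$. Set
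$$b(T)=\max_{T'\ge T}\frac{2R^*(T')^2}{T'} .$$
By \eqref{sub}, the maximum is attained and $b(T)\to0$. Moreover $Tb(T)\to\infty$, and $R(t)^2\le b(T)\max\{T,|t|\}$ for all $t$. We call $T$ \emph{extremal} if the maximum is attained at $T'=T$. For every $T$ there is an extremal $T'\ge T$ with $b(T')=b(T)$.

Given any sequence $T_k\to\infty$, put $b_k=b(T_k)$, $L_k=(b_kT_k)^{1/2}$ and
$$u_k(t,x)=L_k^\kappa u(L_k^2t,L_kx),\qquad U_k(s,x)=u_k(s/b_k,x).$$
Lemma \ref{lem-ext} applies to $u_k$ with $b=b_k$. Let $\ell_k(s)$ and $m_k(s)$ be the moments \eqref{moments} of $F(u_k)$ at time $s/b_k$. By \eqref{moment-bound},
\begin{equation}\label{growth}
|\ell_k(s)|\lesssim\langle s\rangle^{\kappa/2},\qquad |m_k(s)|\lesssim\langle s\rangle^{\kappa/2+1}.
\end{equation}

\begin{lemma}\label{lem-slow}
After passing to a subsequence, $\ell_k$ converges locally uniformly to a polynomial $P$ of degree at most $\kappa/2$, with $P(0)=0$. For every $s$,
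$$U_k(s)\to Q[P(s)]\ \text{ in }C^1_{\rm loc}(0,\infty),\qquad m_k(s)\to c_1P(s)|P(s)|^{2/\kappa}.$$
If all the $T_k$ are extremal, then $P\not\equiv0$.
\end{lemma}

\begin{proof}
Let $s_k$ be a bounded sequence. By Lemma \ref{lem-compact}, a subsequence of $u_k(s_k/b_k+\cdot)$ converges to an element of $\cN$ whose radius is bounded. By Proposition \ref{prop-bounded}, the limit is $Q[l]$ for some $l$. By \eqref{ext} and dominated convergence, $\ell_k(s_k+b_kt)\to l$ locally uniformly in $t$, and $m_k(s_k)\to c_1l|l|^{2/\kappa}$. In particular,
\begin{equation}\label{slowvar}
\ell_k(s+b_kt)-\ell_k(s)\to0\quad\text{uniformly for bounded }s\text{ and }t .
\end{equation}

Fix a function $\zeta$ such that $\hat\zeta\in C_0^\infty(\R)$ is real, even, equal to $1$ near $0$, and nonincreasing on $[0,\infty)$. For dyadic $\nu\ge1$ let
$$\ell_k^\nu(s)=\int\zeta(\sigma)\ell_k(s+\sigma/\nu)\,d\sigma .$$
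Let $s$ range over a bounded set. Lemma \ref{lem-moment} with $\omega=b_k\nu$ gives $|\ell_k^{2\nu}-\ell_k^\nu|\lesssim b_k\nu$ for $1\le\nu\le b_k^{-1}$. Given a small $\epsilon>0$, choose $\nu_k\sim\epsilon/b_k$. Summing, we get $|\ell_k^{\nu_k}-\ell_k^1|\lesssim\epsilon$. On the other hand, $\ell_k^{\nu_k}-\ell_k\to0$ by \eqref{growth} and \eqref{slowvar}. Thus $\ell_k-\ell_k^1\to0$ locally uniformly.

The functions $\ell_k^1$ are locally bounded and equicontinuous. So a subsequence of $\ell_k$ converges locally uniformly to a function $P$ with $|P(s)|\lesssim\langle s\rangle^{\kappa/2}$. Lemma \ref{lem-moment} with $\omega=b_k$ shows that $\int\varphi P=0$ whenever $\hat\varphi\in C_0^\infty(\R\setminus\{0\})$. Hence $P$ is a polynomial of degree at most $\kappa/2$.

By the first paragraph, $U_k(s_k)\to Q[P(s)]$ whenever $s_k\to s$, and $m_k$ has the stated limit. Since $L_k\to\infty$, we have $U_k(0)\wto0$, so $P(0)=0$. Finally, if $T_k$ is extremal, then $R^*(T_k)=L_k/\sqrt2$. So there are $|s_k|\le1$ and $r_k\in[\frac12,1]$ with $r_k^\kappa|U_k(s_k,r_k)|>\epsilon_0$, and $P\not\equiv0$.
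\end{proof}

\subsubsection{\textbf{The non-resonant dimensions}}

\begin{lemma}\label{lem-convex}
If the polynomial in Lemma \ref{lem-slow} is not zero, then $d=\kappa/2=(n-4)/4$ is an integer and $P(s)=cs^d$.
\end{lemma}

\begin{proof}
For $n\le8$ this follows from $P(0)=0$ and $\deg P\le\kappa/2\le1$. Let $n\ge9$, so that $\kappa>2$ and $\Lambda W\in L^2$. We restrict $s$ to an interval $(0,s_0)$ on which $P\ne0$. There $Q[P(s)]=\pm W_{\mu(s)}$, and $\mu^2$ is a positive multiple of $|P|^{2/\kappa}$.

Apply Lemma \ref{lem-virial} to $u_k$ with $\varrho=b_k^{-1/2}$, and write $\chi_k$ for the cut-off. By \eqref{ext}, the error term is $O(b_k^\kappa)$. Since $\partial_t=b_k\partial_s$, the function $\cV_k(s)=-\int\chi_k\,\partial_sU_k\,\Lambda U_k\,dx$ satisfies
\begin{equation}\label{slow-virial}
\cV_k'(s)=2\int\chi_k|\partial_sU_k|^2dx+O(b_k^{\kappa-2}).
\end{equation}
On the support of $\chi_k$, \eqref{ext} gives $|\Lambda U_k|\lesssim\min\{r^{-\kappa},r^{-2\kappa}\}$, which belongs to $L^2(\R^n)$. Hence $\chi_k^{1/2}\Lambda U_k$ is bounded in $L^\infty_sL^2_x$ and converges to $\pm\Lambda W_\mu$ in $L^2_{s,x}$.

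Let $\phi\in C_0^\infty(0,s_0)$ be real, and put $I_k=\iint\phi^2\chi_k|\partial_sU_k|^2$. Testing \eqref{slow-virial} against $\phi^2$ gives $I_k\lesssim I_k^{1/2}+o(1)$, so $I_k$ is bounded. Therefore $\chi_k^{1/2}\partial_sU_k$ converges weakly in $L^2_{s,x}$, locally in $s$, to
$$\pm\partial_sW_\mu=\mp\frac{\mu'}{\mu}\Lambda W_\mu .$$
We now pass to the limit in \eqref{slow-virial}. Using weak lower semicontinuity and $\|\Lambda W_\mu\|_2^2=\mu^4\|\Lambda W\|_2^2$, we obtain
$$(\mu^3\mu')'\ge2\mu^2(\mu')^2,\qquad\text{that is,}\qquad(\mu^2)''\ge0 .$$
Thus $|P|^{2/\kappa}$ is convex on $(0,s_0)$. It vanishes at $0$, so it is $O(s)$ as $s\to0^+$. Hence $P$ vanishes at $0$ to order at least $\kappa/2$. Since $\deg P\le\kappa/2$, the lemma follows.
\end{proof}

If $4$ does not divide $n$, Lemmas \ref{lem-slow} and \ref{lem-convex} contradict each other along a sequence of extremal $T_k$. This proves Proposition \ref{prop-unbounded} in those dimensions.

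\subsubsection{\textbf{The resonant dimensions}}
It remains to treat $n=4d+4$ with an integer $d\ge1$.

\medskip
\noindent\textbf{The proof of Proposition \ref{prop-unbounded} in the resonant case.}
Let $\zeta$ be as in the proof of Lemma \ref{lem-slow}, and let $\eta=(-1)^d\zeta^{(d)}$, so that $\int\eta(s)s^dds=d!$. Define
$$\mathcal B(T)=T^{-1-d}\int_\R\int_{|x|^2\le T}\eta(t/T)\,F(u(t,x))\,dx\,dt .$$
Consider any sequence $T_k\to\infty$. Since $L_k^\kappa=(b_kT_k)^d$, we have
$$\mathcal B(T_k)=b_k^d\int\eta\,\ell_k\,ds .$$
In particular $\mathcal B(T)\to0$ as $T\to\infty$. By Lemmas \ref{lem-slow} and \ref{lem-convex}, along a subsequence $P(s)=cs^d$ for some $c\in\R$, and
\begin{equation}\label{B1}
\mathcal B(T_k)=b_k^d\big(d!\,c+o(1)\big).
\end{equation}

We next compare $\mathcal B(2T_k)$ with $\mathcal B(T_k)$. Put $\theta(s)=\frac12\zeta(s/2)-\zeta(s)$ and
$$\varphi(s)=2^{-1-d}\eta(s/2)-\eta(s)=(-1)^d\theta^{(d)}(s).$$
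The function $\hat\theta(\tau)=\hat\zeta(2\tau)-\hat\zeta(\tau)$ is nonpositive, vanishes near $0$, and is not identically zero. By \eqref{ext}, the integral of $|F(U_k(s))|$ over $1\le b_k|x|^2\le2$ is $O(b_k^2\langle s\rangle^{d+2})$. Hence Lemma \ref{lem-moment} with $\omega=b_k$ gives
$$\mathcal B(2T_k)-\mathcal B(T_k)=b_k^d\Big(\int\varphi\,\ell_k\,ds+O(b_k^2)\Big)
=\frac{b_k^{d+1}}{2n}\Big(\int(|D|\varphi)\,m_k\,ds+o(1)\Big).$$
By Lemma \ref{lem-slow}, $m_k(s)\to c_1c|c|^{1/d}s^d|s|$, and \eqref{growth} allows us to pass to the limit in the last integral. Integrating by parts, we find
$$\int(|D|\varphi)\,s^d|s|\,ds=(d+1)!\int(|D|\theta)\,|s|\,ds=-\frac{(d+1)!}{\pi}\int\frac{\hat\theta(\tau)}{|\tau|}\,d\tau>0 .$$
Therefore, with a constant $c_2>0$,
\begin{equation}\label{B2}
\mathcal B(2T_k)-\mathcal B(T_k)=b_k^{d+1}\big(c_2\,c|c|^{1/d}+o(1)\big).
\end{equation}

Finally we choose the sequence. Along extremal $T_k$ we always have $c\ne0$. So by \eqref{B1} there is $c_0>0$ such that $|\mathcal B(T)|\ge c_0b(T)^d>0$ for all large extremal $T$. Since $\mathcal B(T)\to0$, we can pick $T_k\to\infty$ with
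$$|\mathcal B(T_k)|=\max_{T\ge T_k}|\mathcal B(T)| .$$
Comparing with an extremal $T'\ge T_k$ for which $b(T')=b_k$, we get $|\mathcal B(T_k)|\ge c_0b_k^d$. Hence $c\ne0$ for this sequence as well. Now \eqref{B1} and \eqref{B2} give $|\mathcal B(2T_k)|>|\mathcal B(T_k)|$ for large $k$, contrary to the choice of $T_k$.

This completes the proofs of Proposition \ref{prop-unbounded} and Theorem \ref{thm-rigid}.
\cqd

\section{The resolution into ground states}
In this section $u$ is as in Theorem \ref{thm-main}. By \eqref{cook}, $e^{-it\Delta}\psi(t)$ has a weak limit $\psi_+$ as $t\to T_+$. Let $u_L$ be the free wave associated with $e^{it\Delta}\psi_+$, and put
$$v=u-u_L,\qquad \psi_v=\psi-e^{it\Delta}\psi_+ .$$
As $t\to T_+$, the function $u_L(t)$ converges in $L^q$ to a limit $u_*$, which is zero if $T_+=\infty$. We first decompose $v$ in $L^q$, and then estimate the remainder in the energy norm.

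\subsection{The decomposition in $L^q$}

\begin{lemma}\label{lem-profile}
Let $t_k\to T_+$ and $\lambda_k>0$. Along a subsequence, $\lambda_k^\kappa v(t_k,\lambda_k\cdot)$ converges weakly in $\dot H^2$ to a stationary solution $Q$. If $Q\neq0$, then $\lambda_k^2/\min\{t_k,T_+-t_k\}\to0$, and
$$\lambda_k^\kappa v(t_k+\lambda_k^2t,\lambda_k\cdot)\wto Q\quad\text{locally uniformly in }t .$$
\end{lemma}

\begin{proof}
If $T_+<\infty$ and $\lambda_k$ has a limit in $(0,\infty)$, the weak limit is $0$ by the definition of $\psi_+$. We may therefore assume that $t_k+|\log\lambda_k|\to\infty$.

Extend $\psi$ by $e^{it\Delta}\psi(0)$ for $t<0$ and by $e^{it\Delta}\psi_+$ for $t\ge T_+$. The functions $\lambda_k^\kappa u(t_k+\lambda_k^2t,\lambda_kx)$ then satisfy the equation of Lemma \ref{lem-compact} with
$$J_k=\big[-t_k/\lambda_k^2,\ (T_+-t_k)/\lambda_k^2\big).$$
Their asymptotic states are rescalings of $e^{it_k\Delta}\psi(0)$ and $e^{it_k\Delta}\psi_+$, which tend weakly to zero by \eqref{weak0}. The same is true of the rescalings of $u_L$. By Lemma \ref{lem-compact} and Theorem \ref{thm-rigid}, a subsequence converges to a stationary solution $Q$. If $Q\neq0$, the limit of $J_k$ must be $\R$.
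\end{proof}

\begin{proposition}\label{prop-Lq}
There exist $N\ge0$, signs $\iota_j$ and positive locally Lipschitz functions $\lambda_j$ satisfying \eqref{scales} such that, as $t\to T_+$,
\begin{equation}\label{Lq}
\Big\|v(t)-\sum_{j=1}^N\iota_jW_{\lambda_j(t)}\Big\|_q\to0,\qquad \lambda_j(t)\lambda_j'(t)\to0 .
\end{equation}
\end{proposition}

\begin{proof}
We first work along a sequence $t_k\to T_+$ and pass to subsequences freely. If $\|r^\kappa v(t_k)\|_\infty\not\to0$, we rescale at a radius where half of this norm is attained. The weak limit is not zero, so by Lemma \ref{lem-profile} it is $\pm W$ after an adjustment of the scale.

We subtract this ground state and repeat the procedure with the remainder. The remainder tends weakly to zero at each of the previous scales. Hence the new scale is asymptotically separated from them, and at the new scale the remainder and $v(t_k)$ have the same weak limit. Each step lowers the limit of $\|\Delta\cdot\|_2^2$ by $\|\Delta W\|_2^2$. So the procedure stops after at most $N_0$ steps, where $N_0$ depends only on the bound \eqref{bounded}. By \eqref{radial}, the last remainder tends to zero in $L^q$.

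For $N\le N_0$ and $\iota\in\{\pm1\}^N$, let $\mathcal O_\epsilon(N,\iota)\subset L^q$ be the open $\epsilon$-neighbourhood of the set of sums $\sum_{j\le N}\iota_jW_{\lambda_j}$ with $\lambda_j<\epsilon\lambda_{j+1}$. We have just shown that, for every $\epsilon$, the function $v(t)$ lies in the union of these sets when $t$ is close to $T_+$.

Suppose that two sequences of such sums, with $\epsilon\to0$, differ by $o(1)$ in $L^q$. Comparing weak limits at each scale, we see that they eventually have the same $N$ and $\iota$, and that the ratios of corresponding scales tend to $1$. So for small $\epsilon$ the sets $\mathcal O_\epsilon(N,\iota)$ are disjoint, and the scales of an element are determined up to a factor $2$.

Since $v$ is continuous in $L^q$, it follows that $(N,\iota)$ is eventually constant. We can then choose $\lambda_j(t)$ so that the first limit in \eqref{Lq} holds and the scales separate. Lemma \ref{lem-profile} gives the rest of \eqref{scales}. For $t$ near $T_+$ and $t'$ sufficiently close to $t$, we also have
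\begin{equation}\label{comparable}
\tfrac12\le\lambda_j(t')/\lambda_j(t)\le2 .
\end{equation}

It remains to regularize the scales. By the last assertion of Lemma \ref{lem-profile}, for each $t'\in[t,t+\lambda_j(t)^2]$ there is an index $i$ with $\lambda_i(t')=(1+o(1))\lambda_j(t)$, uniformly as $t\to T_+$. By \eqref{comparable} and the separation of scales, $i$ is locally constant in $t'$. Hence $i=j$.

Starting close to $T_+$, define times by $s_{l+1}=s_l+\lambda_j(s_l)^2$. They stay below $T_+$ by \eqref{scales}, and they converge to $T_+$ by \eqref{comparable}. We replace $\lambda_j$ by its piecewise linear interpolation at these times. This changes $\lambda_j$ by a factor $1+o(1)$, and the new function satisfies $\lambda_j\lambda_j'\to0$.
\end{proof}

\subsection{The remainder in the energy norm}

\noindent\textbf{The proof of Theorem \ref{thm-main}.}
With the parameters of Proposition \ref{prop-Lq}, let
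$$h=\psi_v+\sum_{j=1}^N\iota_j\Delta W_{\lambda_j}.$$
The norm in \eqref{resolution} equals $\|h(t)\|_2$. We show that it has a limit, and then that its lower limit is zero.

By the definition of $\psi_+$, we have $\langle\psi_v,e^{it\Delta}\psi_+\rangle\to0$. By \eqref{Lq} and $\Delta^2W\in L^{q'}$, we have $\operatorname{Re}\langle h,\Delta W_{\lambda_j}\rangle\to0$. Together with \eqref{scales}, this gives
\begin{align*}
\|\psi\|_2^2&=\|\psi_+\|_2^2+N\|\Delta W\|_2^2+\|h\|_2^2+o(1),\\
\|u\|_q^q&=\|u_*\|_q^q+N\|W\|_q^q+o(1).
\end{align*}
Since the energy is conserved, $\|h(t)\|_2$ converges as $t\to T_+$.

To apply Lemma \ref{lem-small} we remove the slowly decaying tail of $W$. For a small dyadic $\epsilon$, let $W^\epsilon=P_{>\epsilon}W$, which is a Schwartz function, and let $F^\epsilon=P_{\le1/\epsilon}F(u_*)$. Set
$$h^\epsilon=\psi_v+\sum_j\iota_j\Delta W^\epsilon_{\lambda_j}+i(T_+-t)F^\epsilon ,$$
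where all terms containing $F^\epsilon$ are omitted if $T_+=\infty$. By \eqref{weak0}, $e^{-it\Delta}h^\epsilon(t)\wto0$ as $t\to T_+$. Moreover
\begin{equation}\label{approx}
\limsup_{t\to T_+}\|h^\epsilon-h\|_2\le N\|P_{\le\epsilon}\Delta W\|_2 .
\end{equation}
We compute $(i\partial_t+\Delta)h^\epsilon=G_1+G_2$, where
\begin{align*}
G_1&=F^\epsilon+\sum_j\iota_j\Delta^2W^\epsilon_{\lambda_j}-F(u),\\
G_2&=-i\sum_j\iota_j\frac{\lambda_j'}{\lambda_j}\Delta(\Lambda W^\epsilon)_{\lambda_j}+i(T_+-t)\Delta F^\epsilon .
\end{align*}
By scaling, the $j$-th term of $G_2$ has norm $C_\epsilon|\lambda_j\lambda_j'|$ in $Y_{1/8}$. So $\|G_2(t)\|_{Y_{1/8}}\to0$.

By \eqref{Lq} and \eqref{scales}, $F(u)-F(u_*)-\sum_j\iota_jF(W_{\lambda_j})\to0$ in $L^{q'}$. Since $\Delta^2W=F(W)$, it follows that
$$\limsup_{t\to T_+}\|G_1(t)\|_{q'}\le\|P_{>1/\epsilon}F(u_*)\|_{q'}+N\|P_{\le\epsilon}F(W)\|_{q'}=:\delta(\epsilon),$$
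and $\delta(\epsilon)\to0$ as $\epsilon\to0$. By the second bound in \eqref{besov}, $G_1$ is bounded in $Y_{1/4}$, uniformly in $t$ and $\epsilon$. The first bound in \eqref{besov} and Lemma \ref{lem-small} now give
$$\liminf_{t\to T_+}\|h^\epsilon(t)\|_2\lesssim\delta(\epsilon)^{1/2}.$$
We combine this with \eqref{approx} and let $\epsilon\to0$. Hence $\|h(t)\|_2\to0$, and Theorem \ref{thm-main} is proved.
\cqd

\section{Appendix}
For completeness we prove the two standard facts used above.

\subsection{The localized virial identity}
Let $\chi\ge0$ be smooth and radial, with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$. Put $\chi^\varrho=\chi(\cdot/\varrho)$.

\begin{lemma}\label{lem-virial}
For $u\in\cN$ and $\varrho>0$,
$$-\frac d{dt}\int\chi^\varrho u_t\Lambda u\,dx=2\int\chi^\varrho u_t^2\,dx+O(e_\varrho(t)),$$
where
$$e_\varrho(t)=\int_{\varrho\le|x|\le2\varrho}\Big(|\psi|^2+\frac{u_r^2}{r^2}+\frac{u^2}{r^4}+|u|^q\Big)dx .$$
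\end{lemma}

\begin{proof}
First use the cut-off $\tilde\chi=\chi^\varrho-\chi^{\varrho'}$ with $\varrho'<\varrho/2$. We multiply the equation by $\tilde\chi\Lambda u$ and use the identities
\begin{gather*}
u_t\Lambda u_t=\tfrac12\operatorname{div}(xu_t^2)-2u_t^2,\qquad
\Delta u\,\Delta\Lambda u=\tfrac12\operatorname{div}\big(x|\Delta u|^2\big),\\
F(u)\Lambda u=\tfrac1q\operatorname{div}\big(x|u|^q\big).
\end{gather*}
This gives the formula with $\tilde\chi$ in place of $\chi^\varrho$ and with the error $O(e_\varrho+e_{\varrho'})$. The computation is justified by mollifying in $x$. Indeed, after integration by parts the quadratic terms are continuous on $H^2_{\rm loc}\times L^2_{\rm loc}$, and $F(u)$ is bounded near the support of $\tilde\chi$ by \eqref{radial}.

By the Hardy, Rellich and Sobolev inequalities, $e_{\varrho'}(t)$ is uniformly bounded, and for each $t$ it tends to zero as $\varrho'\to0$ or $\varrho'\to\infty$. So we may let $\varrho'\to0$ in the integrated identity.
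\end{proof}

\subsection{The classification of stationary solutions}
The comparison argument below goes back to McKenna and Reichel \cite{MR}.

\begin{lemma}\label{lem-stat}
If $Q\in\dot H^2$ is real and radial and $\Delta^2Q=F(Q)$, then $Q=0$ or $Q=\pm W_\lambda$ for some $\lambda>0$.
\end{lemma}

\begin{proof}
We have $Q=\Delta^{-2}F(Q)$, and the mean of $|x-y|^{-2\kappa}$ over $|y|=\rho$ is $O(\max\{r,\rho\}^{-2\kappa})$. Hence $g=r^\kappa|Q|$ satisfies
$$g(r)\lesssim\int_0^\infty\min\{r/\rho,\rho/r\}^\kappa g(\rho)^p\,\frac{d\rho}\rho .$$
The function $g$ is bounded and tends to zero as $r\to0$. Fix $\alpha\in(\kappa/p,\kappa)$. Then $g^p\le\epsilon g+C_\epsilon r^\alpha$ for every $\epsilon>0$. The integral operator maps $\delta+r^\alpha$ to at most a constant multiple of itself, uniformly in $\delta>0$. Absorbing $\sup g/(\delta+r^\alpha)$ and letting $\delta\to0$, we get $g\lesssim r^\alpha$. A second use of the integral inequality gives $g\lesssim r^\kappa$. So $Q$ is bounded, and $Q\in C^4$ by elliptic regularity.

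Choose $\tilde Q\in\{0\}\cup\{\pm W_\lambda\}$ with $\tilde Q(0)=Q(0)$, and let $f=Q-\tilde Q$. Suppose that $\Delta f(0)>0$. Since $F$ is increasing, $\Delta^2f\ge0$ as long as $f\ge0$. By continuity, $\Delta f\ge\Delta f(0)$ and $f\ge r^2\Delta f(0)/(2n)$ for all $r$. This contradicts $f\in L^q$. The case $\Delta f(0)<0$ is excluded in the same way. Thus $\Delta f(0)=0$, and $f=0$ by uniqueness for the radial initial value problem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CLSY} M. Chen, P. Li, A. Soffer and X. Yao, \emph{Decay estimates for Beam equations with potential in dimension three}, J. Funct. Anal. 288 (2025).

\bibitem{CCWY} S. Chen, H. Cheng, Z. Wan and X. Yao, \emph{Decay estimates for the two-dimensional Beam equation with potentials}, arXiv:2606.16793.

\bibitem{CDKM} C. Collot, T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial quadratic wave equation in space dimension 6}, Vietnam J. Math. 52 (2024).

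\bibitem{DKMM} T. Duyckaerts, C. Kenig, Y. Martel and F. Merle, \emph{Soliton resolution for critical co-rotational wave maps and radial cubic wave equation}, Comm. Math. Phys. 391 (2022).

\bibitem{DKM13} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013).

\bibitem{DKM23} T. Duyckaerts, C. Kenig and F. Merle, \emph{Soliton resolution for the radial critical wave equation in all odd space dimensions}, Acta Math. 230 (2023).

\bibitem{FSWY} H. Feng, A. Soffer, Z. Wu and X. Yao, \emph{Decay estimates for higher order elliptic operators}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for the energy-critical nonlinear wave equation in the radial case}, Ann. PDE 9 (2023).

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{On unique continuation for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. 56 (2003).

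\bibitem{KTV} R. Killip, T. Tao and M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. 11 (2009).

\bibitem{KVZ} R. Killip, M. Visan and X. Zhang, \emph{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE 1 (2008).

\bibitem{KKO} K. Kim, S. Kwon and S.-J. Oh, \emph{Soliton resolution for equivariant self-dual Chern-Simons-Schr\"odinger equation in weighted Sobolev class}, arXiv preprint (2022).

\bibitem{KK} T. Kim and S. Kwon, \emph{Soliton resolution for Calogero-Moser derivative nonlinear Schr\"odinger equation}, arXiv preprint (2024).

\bibitem{LS} S. Levandosky and W. Strauss, \emph{Time decay for the nonlinear beam equation}, Methods Appl. Anal. 7 (2000).

\bibitem{LiuS} B. Liu and A. Soffer, \emph{The large time asymptotics of nonlinear multichannel Schr\"odinger equations}, arXiv preprint.

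\bibitem{MR} P. J. McKenna and W. Reichel, \emph{Radial solutions of singular nonlinear biharmonic equations and applications to conformal geometry}, Electron. J. Differential Equations (2003), No. 37.

\bibitem{P07} B. Pausader, \emph{Scattering and the Levandosky-Strauss conjecture for fourth-order nonlinear wave equations}, J. Differential Equations 241 (2007).

\bibitem{P10} B. Pausader, \emph{Scattering for the defocusing beam equation in low dimensions}, Indiana Univ. Math. J. 59 (2010).

\bibitem{SW} A. Soffer and X. Wu, \emph{On the large time asymptotics of Schr\"odinger type equations with general data}, arXiv preprint (2022).

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).

\end{thebibliography}

\end{document}
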